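\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,tikz}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\OO}{\mathcal{O}}
\newcommand{\wh}{\mathord{\circ}}
\newcommand{\bl}{\mathord{\bullet}}
\newcommand{\arc}[1]{\lceil #1\rceil}
\newcommand{\ket}[1]{|#1\rangle}
\newcommand{\sL}{\mathsf{L}}
\newcommand{\sR}{\mathsf{R}}
\newcommand{\sK}{\mathsf{K}}
\newcommand{\sU}{\mathsf{U}}
\newcommand{\Left}{\mathsf{Left}}
\newcommand{\Right}{\mathsf{Right}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\LG}{\mathrm{LG}}
\newcommand{\OG}{\mathrm{OG}}
\newcommand{\Fl}{\mathrm{Fl}}
\newcommand{\wt}{\mathtt{wt}}
\newcommand{\CPD}{\mathtt{CPD}}

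\begin{document}

\title{Equivariant $K$-theory of maximal isotropic Grassmannians}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We extend the theorem of [O.~Pechenik-A.~Yong '15] beyond type $A$. That is, we give a Littlewood-Richardson rule for the torus-equivariant $K$-theory of Lagrangian and maximal orthogonal Grassmannians. Each term is positive in the sense of [D.~Anderson-S.~Griffeth-E.~Miller '11]. One specialization gives the equivariant $K$-theory of ordinary Grassmannians. Another gives a rule for the ordinary $K$-theory of Lagrangian Grassmannians, as asked for by [A.~Buch-V.~Ravikumar '12]. The rule counts \emph{clan pipe dreams}, and its proof rests on a reflection equation.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}\label{sec:intro}

\subsection{Overview}
Let $E=\mathbb{C}^n$ have basis $e_1,\dots,e_n$. Give $E\oplus E^*$ its natural symplectic form ({\bf type $C$}) or its natural symmetric form ({\bf type $D$}), and let $X$ be the variety of $n$-dimensional isotropic subspaces. The torus ${\sf T}=(\mathbb{C}^\times)^n$ acts on $e_i$ by the character $t_i$. Its fixed points are
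\[V_\lambda=\langle e_i: i\in\lambda\rangle\oplus\langle e_i^*: i\notin\lambda\rangle,\qquad \lambda\subseteq[n]:=\{1,\dots,n\}.\]
In type $C$, $X$ is the Lagrangian Grassmannian $\LG(n,2n)$. In type $D$, $X$ has two components, and $\OG(n,2n)$ is the one containing the $V_\lambda$ with $\#\lambda$ even.

Let ${\sf B}$ be the Borel subgroup of ${\sf Sp}_{2n}$ or ${\sf SO}_{2n}$ that is upper triangular in the basis $e_n^*,\dots,e_1^*,e_1,\dots,e_n$, and let ${\sf B}_-$ be its opposite. The {\bf Schubert variety} $X^\lambda=\overline{{\sf B}_-V_\lambda}$ has codimension $|\lambda|$, where $|\lambda|:=\sum_{i\in\lambda}i$ in type $C$ and $|\lambda|:=\sum_{i\in\lambda}(i-1)$ in type $D$. The classes $\OO^\lambda=[\OO_{X^\lambda}]$ are a basis of $K_{\sf T}(X)$ over $\Lambda:=\mathbb{Z}[t_1^{\pm1},\dots,t_n^{\pm1}]$. Define $K_{\lambda,\mu}^\nu\in\Lambda$ by
\[\OO^\lambda\cdot\OO^\mu=\sum_\nu K_{\lambda,\mu}^\nu\,\OO^\nu .\]

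We write the {\bf positive roots} as monomials: they are $t_it_j$ and $t_j/t_i$ for $i<j$, together with the $t_i^2$ in type $C$. Call an element of $\Lambda$ {\bf positive} if it is a polynomial with nonnegative integer coefficients in the elements $z-1$, for $z$ a positive root. (Since $zz'-1=(z-1)(z'-1)+(z-1)+(z'-1)$, simple roots suffice.) D.~Anderson-S.~Griffeth-E.~Miller \cite{AGM} showed geometrically that $(-1)^{|\nu|-|\lambda|-|\mu|}K_{\lambda,\mu}^\nu$ is positive. We give a combinatorial rule that exhibits this positivity.

Here is what was known. For the Grassmannian $\Gr_k(\mathbb{C}^n)$, O.~Pechenik-A.~Yong \cite{PY} gave the first positive rule in equivariant $K$-theory, unifying the problems solved by A.~Buch \cite{Buch} and A.~Knutson-T.~Tao \cite{KT}; see also M.~Wheeler-P.~Zinn-Justin \cite{WZJ}. Later extensions stay in type $A$. A.~Knutson-P.~Zinn-Justin treated two-step flag varieties \cite{KZJ1} and permutations with separated descents \cite{KZJ3}. N.~Fan-P.~Guo-R.~Xiong \cite{FGX} added a second set of equivariant parameters to the latter rule. A positive Pieri rule for all type $A$ flag varieties, with quantum parameters, appeared recently in \cite{FGLX}.

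For $X$, the rule in ordinary cohomology comes from work of J.~Stembridge \cite{Stembridge} and P.~Pragacz \cite{Pragacz}. E.~Clifford-H.~Thomas-A.~Yong \cite{CTY} proved a rule for the ordinary $K$-theory of $\OG(n,2n)$. For $\LG(n,2n)$, A.~Buch-V.~Ravikumar \cite{BR} proved a $K$-theoretic Pieri rule and asked for a full Littlewood-Richardson rule. In equivariant cohomology there are Pieri rules \cite{LR,CI}, and the general product for $\OG(n,2n)$ is the subject of a report by T.~Ikeda \cite{Ikeda}. In $K_{\sf T}(X)$ one has the Chevalley formula \cite{LP} and formulas for the case $\lambda=\nu$ \cite{GKr}.

Theorem~\ref{thm:main} is a positive rule for every $K_{\lambda,\mu}^\nu$. To our knowledge it is the first such rule for $\LG(n,2n)$ or $\OG(n,2n)$, and for $\LG(n,2n)$ it is new even non-equivariantly. The coefficients computed in \cite{PY} are specializations of the Lagrangian ones, and our rule specializes term by term to a positive rule for them (Corollary~\ref{cor:typeA}).

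Several ingredients come from earlier work. Our tiles are those of the \emph{bumpless pipe dreams} of T.~Lam-S.~Lee-M.~Shimozono \cite{LLS}, with the $K$-theoretic weights of A.~Weigandt \cite{Weigandt}; for the Yang-Baxter equation in this setting see \cite{BS}. The right half of our board is a variant of the pipe puzzles of \cite{FGX}, and we follow that paper in using recurrences that come from the Weyl group action. Triangular bumpless pipe dreams, like the left half of our board, are used by Z.~Hamaker-A.~Weigandt \cite{HW} and E.~Marberg-A.~Morales-T.~Yu \cite{MMY} in connection with orbit closures in type $A$ flag varieties. I.~Halacheva-A.~Knutson-P.~Zinn-Justin \cite{HKZJ} used a reflection equation to restrict Schubert classes to symplectic Grassmannians. Clans were applied to other Schubert products in \cite{Wyser,CFXY}. What we add is a factorization of $K_{\lambda,\mu}^\nu$ through a two-step flag variety (Proposition~\ref{prop:geomcut}), and a rule for the isotropic factor, built from a solution of the reflection equation with values in clans.

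\subsection{Clans}
A {\bf clan} of size $m$ is an involution $\sigma$ of $[m]$ whose fixed points are colored white ($\wh$) or black ($\bl$). In type $D$ we allow no fixed points. We picture $m$ points in a row, with $i$ and $\sigma(i)$ joined by an {\bf arc}, and write $\lceil$ and $\rceil$ for the two ends of an arc. Thus $\arc{\wh}\bl$ is the transposition $(1\,3)$ of $[4]$, with $2$ white and $4$ black. Juxtaposition denotes concatenation.

A {\bf meeting at $i$} changes $\sigma$ as follows.
\begin{itemize}
\item[(M.1)] If $i$ and $i+1$ are fixed points of the same color, they lose their color and are joined by an arc. This is a {\bf merge}.
\item[(M.2)] If $i$ and $i+1$ are not both fixed and $\sigma(i)<\sigma(i+1)$, the two points trade places, each keeping its arc or color. This is a {\bf crossing}.
\item[(M.3)] In type $D$, if $\sigma(i)=i+1$, the meeting is {\bf forbidden}.
\item[(M.4)] In all other cases $\sigma$ is unchanged. This is a {\bf bump}.
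\end{itemize}
In type $C$, after one reverses the color of every second fixed point, this is the Richardson-Springer monoid action \cite{RS} on clans. The use of two colors was suggested by the Lusztig-Vogan module \cite{LV} of $({\sf GL}_m,{\sf O}_m)$. The type $D$ action is the one behind E.~Marberg's symplectic Hecke words \cite{Marberg}.

Let $p\geq 0$ and let $\eta\in\{0,1\}^m$ have $r$ zeros. The {\bf target clan} $\sigma(p,\eta)$ has size $p+m$. For $1\le j\le r$, its point $p-r+j$ is joined to $p+i$, where $\eta_i$ is the $j$th zero of $\eta$. Two groups of points remain: the points $1,\dots,p-r$, and the points $p+i$ with $\eta_i=1$. In type $C$, the first group is black and the second is white. In type $D$, within each group we join the first point to the second, the third to the fourth, and so on. If this is impossible (because $p<r$, or by parity), then $\sigma(p,\eta)$ does not exist. We identify subsets of $[n]$ with their indicator words.

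\begin{example}
In type $C$, a meeting at $1$ turns $\bl\bl\wh$ into $\arc{}\wh=\sigma(1,01)$. A further meeting at $2$ gives $\arc{\wh}=\sigma(1,10)$. After that, every meeting is a bump.\qed
\end{example}

\subsection{Clan pipe dreams}
The {\bf board} consists of the cells $(i,j)$ with $1\le i\le n$ and $i\le j\le n+i$, in matrix coordinates. The cells $(i,i)$ are {\bf sources}, the cells $(i,n+i)$ are {\bf sinks}, and the others are {\bf inner}. Each inner cell ${\sf x}$ has its own positive root $z({\sf x})$:
\[z(i,j)=t_it_j\quad(i<j\le n),\qquad\qquad z(i,n+j)=t_i/t_j\quad(1\le j<i).\]
The {\bf edges} of the board are the sides shared by two cells, the top sides of the cells $(1,j)$, and the bottom sides of the cells $(n,n+j)$, for $j\in[n]$. So a source has a top and a right edge, and a sink has a left and a bottom edge.

Fix $\lambda,\mu,\nu\subseteq[n]$, all of even cardinality in type $D$. Consider a set of {\bf occupied} edges, together with a clan at each source, such that:
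\begin{itemize}
\item[(P.1)] for $j\in[n]$, the top edge of $(1,j)$ is occupied if and only if $j\notin\mu$, and the bottom edge of $(n,n+j)$ is occupied if and only if $j\in\lambda$;
\item[(P.2)] the occupied edges of each inner cell are: none ({\bf blank}), left and right ({\bf horizontal}), bottom and top ({\bf vertical}), left and top ({\bf j-elbow}), bottom and right ({\bf r-elbow}), or all four ({\bf full});
\item[(P.3)] each sink has exactly one occupied edge;
\item[(P.4)] the occupied edges and the clan of each source $(i,i)$ form a column of the table below. In type $D$ only the two columns with a type $D$ factor are allowed.
\end{itemize}
\[\begin{array}{l|c|cc|cc|cc}
\text{occupied edges}&\text{none}&\text{right}&\text{right}&\text{top}&\text{top}&\text{both}&\text{both}\\ \hline
\text{clan}&\emptyset&\wh&\bl&\wh&\bl&\arc{}&\wh\bl\\ \hline
\text{type $C$ factor}&1-t_i^2&1&t_i&t_i^2&t_i&1&-t_i\\
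\text{type $D$ factor}&1&&&&&1&
\end{array}\]

Draw each full cell as a j-elbow and an r-elbow that touch. The occupied edges then form noncrossing {\bf pipes} that run north and east. Number them $1,2,\ldots$ by their starting edges: first those of the sources $(1,1),\dots,(n,n)$, with top edge before right edge, and then those on the bottom of the board, from left to right. Each full cell is shared by two consecutive pipes.

The {\bf initial clan} is the concatenation of the source clans, followed by $\#\lambda$ copies of $\wh$ in type $C$, or by $\#\lambda/2$ copies of $\arc{}$ in type $D$. It has one point for each pipe. Read the rows from bottom to top, each from left to right. At a full cell shared by pipes $i$ and $i+1$, perform a meeting at $i$. We have a {\bf clan pipe dream} if moreover
\begin{itemize}
\item[(P.5)] no meeting is forbidden, and the final clan is $\sigma(n-\#\mu,\nu)$.
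\end{itemize}
Let $\CPD(\lambda,\mu,\nu)$ be the set of clan pipe dreams. We think of the points of the clan as traveling along occupied edges. In a full cell they go straight at a crossing and turn otherwise.

\subsection{Weights and the main theorem}
For $P\in\CPD(\lambda,\mu,\nu)$, let $\mathtt{bump}(P)$ be the number of bumps and let $\mathtt{sourcewt}(P)$ be the product of the factors of the $n$ sources. Put $t_\mu:=\prod_{i\in\mu}t_i$. The {\bf weight} of $P$ is
\[\wt(P):=(-1)^{\mathtt{bump}(P)}\,\frac{t_\mu}{t_\nu}\,\mathtt{sourcewt}(P)\prod_{{\sf x}\text{ j-elbow}}z({\sf x})\prod_{{\sf x}\text{ blank}}\bigl(1-z({\sf x})\bigr).\]
Set $L_{\lambda,\mu}^\nu:=\sum_P\wt(P)$, summing over $\CPD(\lambda,\mu,\nu)$.

\begin{theorem}[Main Theorem]\label{thm:main}
For both $\LG(n,2n)$ and $\OG(n,2n)$:
\begin{itemize}
\item[(I)] $K_{\lambda,\mu}^\nu=L_{\lambda,\mu}^\nu$.
\item[(II)] For each $P\in\CPD(\lambda,\mu,\nu)$, the element $(-1)^{|\nu|-|\lambda|-|\mu|}\wt(P)$ is a product of positive roots and of distinct factors $z-1$ with $z$ a positive root. In particular it is positive.
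\end{itemize}
\end{theorem}

The type $B$ space $\OG(n-1,2n-1)$ is isomorphic to $\OG(n,2n)$, with the same Schubert varieties and with torus $\{t_1=1\}$. Hence setting $t_1=1$ gives a positive rule in type $B$.

\begin{example}
Take $\LG(2,4)$ and $\lambda=\mu=\{1\}$. Two sets of occupied edges contribute. Sources are shaded.
\[
\begin{tikzpicture}[scale=0.8]
\foreach \s in {0,6}{
\begin{scope}[xshift=\s cm]
\fill[gray!25] (0,1) rectangle (1,2);
\fill[gray!25] (1,0) rectangle (2,1);
\draw[gray] (0,1) grid (3,2);
\draw[gray] (1,0) grid (4,1);
\draw[very thick,rounded corners=8pt,->] (2.5,0)--(2.5,0.5)--(3.5,0.5);
\end{scope}}
\draw[very thick,->] (1.5,0.7)--(1.5,2.2);
\draw[very thick,rounded corners=8pt,->] (1.7,0.5)--(2.5,0.5)--(2.5,1.5);
\draw[very thick,rounded corners=8pt,->] (6.7,1.5)--(7.5,1.5)--(7.5,2.2);
\draw[very thick,rounded corners=8pt,->] (7.5,0.7)--(7.5,1.5)--(8.5,1.5);
\end{tikzpicture}
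\]
The clan pipe dreams are:
\[\begin{array}{c|c|c|c|c|c}
\text{picture}&\text{initial clan}&\text{meeting}&\text{final clan}&\nu&\wt\\ \hline
\text{first}&\arc{}\wh&\text{crossing}&\arc{\wh}&\{1\}&1-t_1^2\\
\text{second}&\wh\wh\wh&\text{merge}&\arc{}\wh&\{2\}&t_1t_2\\
\text{second}&\bl\bl\wh&\text{merge}&\arc{}\wh&\{2\}&t_1^2\\
\text{second}&\bl\wh\wh&\text{bump}&\bl\wh\wh&\{1,2\}&-t_1t_2
\end{array}\]
Hence $\OO^{\{1\}}\cdot\OO^{\{1\}}=(1-t_1^2)\OO^{\{1\}}+(t_1t_2+t_1^2)\OO^{\{2\}}-t_1t_2\OO^{\{1,2\}}$.\qed
\end{example}

Setting every $t_i=1$ gives:

\begin{corollary}[Ordinary $K$-theory]
In $K(\LG(n,2n))$, the coefficient of $\OO^\nu$ in $\OO^\lambda\cdot\OO^\mu$ is $(-1)^{|\nu|-|\lambda|-|\mu|}$ times the number of $P\in\CPD(\lambda,\mu,\nu)$ with no blank cell and no empty source.
\end{corollary}

For $k$-element sets $\lambda,\mu,\nu$, let $\overline K{}_{\lambda,\mu}^\nu$ be the corresponding structure coefficient of $K_{\sf T}(\Gr_k(E))$. After $t_i\mapsto t_i^{-1}$, these are the coefficients of \cite{PY}. The {\bf left half} of the board consists of the columns $1,\dots,n$, and the {\bf right half} of the rest. The last sentence below recovers the strengthened positivity of \cite{PY}.

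\begin{corollary}[Ordinary Grassmannians]\label{cor:typeA}
In type $C$, if $\#\lambda=\#\mu=\#\nu$, then
\[\overline K{}_{\lambda,\mu}^\nu=K_{\lambda,\mu}^\nu(qt_1,\dots,qt_n)\big|_{q=0}.\]
The clan pipe dreams that survive this specialization all have the same left half. Up to the sign $(-1)^{|\nu|-|\lambda|-|\mu|}$, each specialized weight is a sum of square-free monomials in the elements $t_j/t_i-1$ with $i<j$.
\end{corollary}

We do not prove the analogous square-free statement for $X$ itself, because we do not control repetitions in the product of roots in Theorem~\ref{thm:main}(II).

\subsection{Organization}
In Section~\ref{sec:cut} we write both $L_{\lambda,\mu}^\nu$ and $K_{\lambda,\mu}^\nu$ as sums of products of two factors. In Section~\ref{sec:structure} we give recurrences that determine the geometric factors. The base cases are in Section~\ref{sec:base}. In Section~\ref{sec:local} we show that the combinatorial factors obey the same recurrences, using four local identities that are verified in Appendix~\ref{sec:appendix}. Section~\ref{sec:positivity} proves Theorem~\ref{thm:main}(II) and Corollary~\ref{cor:typeA}.

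\section{Two factorizations and a reformulation of Theorem~\ref{thm:main}}\label{sec:cut}

\subsection{Hecke operators}
A {\bf Hecke family} is a sequence of $\Lambda$-modules $\mathcal M_m$ ($m\ge0$) with operators $\tau_1,\dots,\tau_{m-1}$ on $\mathcal M_m$ such that
\[\tau_i^2=-\tau_i,\qquad\tau_i\tau_j=\tau_j\tau_i\ \ (|i-j|\ge2),\qquad\tau_i\tau_{i+1}\tau_i=\tau_{i+1}\tau_i\tau_{i+1}.\]
A standard example is the {\bf word family}, where $\mathcal M_m$ has basis $\{0,1,2\}^m$. Here $\tau_iw$ is $s_iw$, $0$ or $-w$ according as $w_i<w_{i+1}$, $w_i=w_{i+1}$ or $w_i>w_{i+1}$, and $s_i$ exchanges positions $i$ and $i+1$.

In the {\bf clan family}, $\mathcal M_m$ has the clans of size $m$ as a basis. We let $\tau_i\sigma$ be the result of the meeting at $i$ for a merge or crossing, $-\sigma$ for a bump, and $0$ for a forbidden meeting. Let $\ell(\sigma)$ be half of the number of inversions of $\sigma$, plus (type $C$) or minus (type $D$) half of the number of arcs. Each merge or crossing increases $\ell$ by one.

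\begin{lemma}
The clan family is a Hecke family.
\end{lemma}
\begin{proof}
After a meeting at $i$, a second meeting at $i$ is a bump. So $\tau_i^2=-\tau_i$.

Let $|i-j|\ge2$. A meeting at $j$ does not affect the kind of the meeting at $i$ unless $\{i,i+1\}$ is joined to $\{j,j+1\}$. The clans in which these pairs are joined span a submodule on which $\tau_i=\tau_j$. So $\tau_i$ and $\tau_j$ commute.

For the braid relation, call one of the points $i,i+1,i+2$ \emph{external} if it is joined to a point outside these three. If at least two are external, then $\tau_i$ and $\tau_{i+1}$ act as they do on words with three distinct letters.

Suppose exactly one is external. By left-right symmetry, assume its partner lies to the right. Encode the clan as $(k,\pi)$, where $k\in\{1,2,3\}$ is the place of the external point and $\pi$ is the clan formed by the other two. Then $\tau_i$ sends $(3,\pi),(2,\pi),(1,\pi)$ to $(3,\tau_1\pi),(1,\pi),-(1,\pi)$, and $\tau_{i+1}$ sends them to $(2,\pi),-(2,\pi),(1,\tau_1\pi)$. Both triple products send $(k,\pi)$ to $(-1)^{k-1}(1,\tau_1\pi)$.

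If none is external, we are in type $C$ and the three points form a clan $\pi$. Both products negate $\wh\bl\wh$ and $\bl\wh\bl$. Both send any other $\pi$ to $(-1)^{1+\ell(\pi)}\arc{c}$, where $c$ is the color that occurs an odd number of times in $\pi$.
\end{proof}

Let $\phi_{p,\eta}$ be the functional that takes the coefficient of $\sigma(p,\eta)$. It is zero if this clan does not exist.

\begin{lemma}\label{lem:target}
\begin{itemize}
\item[(I)] $\phi_{p,\eta}\tau_i=0$ for $i<p$.
\item[(II)] For $i\geq 1$, $\phi_{p,\eta}\tau_{p+i}$ equals $\phi_{p,s_i\eta}-\phi_{p,\eta}$ if $\eta_i>\eta_{i+1}$, and $0$ otherwise.
\end{itemize}
\end{lemma}
\begin{proof}
A clan can occur in the image of $\tau_j$ only if its own meeting at $j$ is a bump. For $\sigma(p,\eta)$ and $j\neq p$, this happens exactly when $j=p+i$ and $\eta_i\eta_{i+1}=10$. In that case $\sigma(p,\eta)$ arises from itself by a bump, from $\sigma(p,s_i\eta)$ by a crossing, and in no other way.
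\end{proof}

\subsection{Cutting the board}
Given a Hecke family, let $\mathcal V_N=\bigoplus_{o\in\{0,1\}^N}\mathcal M_{o_1+\dots+o_N}\ket{o}$. The word $o$ records which of $N$ edges, listed from northwest to southeast, are occupied. We define operators on two adjacent positions of $o$. When these hold the $j$th and $(j+1)$st ones of $o$, we write $\tau$ for $\tau_j$, and we put $\rho:=1+(1-u)\tau$.
\[\begin{array}{c|cccc}
&\ket{00}&\ket{10}&\ket{01}&\ket{11}\\ \hline
\sL(z)&(1-z)\ket{00}&z\ket{10}+\ket{01}&\ket{10}+\ket{01}&\tau\ket{11}\\
\sU&0&\ket{1}&\ket{1}&0\\
\sR&\ket{00}&\ket{10}+(1-u)\ket{01}&u\ket{01}&\rho\ket{11}\\
\sR^*&\ket{00}&\ket{10}&(1-u)\ket{10}+u\ket{01}&\rho\ket{11}
\end{array}\]
A subscript $k$ means that the operator acts on positions $k,k+1$. The operators $\sR$ and $\sR^*$ depend on a parameter $u$ and are used from Section~\ref{sec:base} on.

An inner cell ${\sf x}$ acts by $\sL(z({\sf x}))$, which turns its (left, bottom) edges into its (top, right) edges. A sink acts by $\sU$. Operators on disjoint positions commute. So cells may be processed in any order in which each cell follows its left and lower neighbors. For the clan family, the source $(i,i)$ is the vector $\sK(t_i)\in\mathcal V_2$, where
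\begin{align*}
\sK(x)&=(1-x^2)\ket{00}+(x^2\wh+x\bl)\ket{10}+(\wh+x\bl)\ket{01}+(\arc{}-x\wh\bl)\ket{11}&&\text{(type $C$)},\\
\sK(x)&=\ket{00}+\arc{}\ket{11}&&\text{(type $D$)}.
\end{align*}

Apply the inner cells of the left half to the concatenation $\sK(t_1)\cdots\sK(t_n)$. This gives a vector $\Left\in\mathcal V_{2n}$ for the clan family. Its positions are the top ends of columns $1,\dots,n$, followed by the right ends of rows $1,\dots,n$ of the left half. For any Hecke family, the right half is an operator $\Right:\mathcal V_{2n}\to\mathcal M_n$. Its input positions are those $n$ row ends, followed by the bottom ends of columns $n+1,\dots,2n$.

For $0\le a\le b\le n$, let $W_{a,b}$ be the set of rearrangements of $2^a1^{b-a}0^{n-b}$. For $w\in W_{a,b}$, let $\overline w$ be $w$ with its $2$'s deleted, and let $o(w)$ be the indicator word of $\{i:w_i\ne2\}$. Write $\mu^c=[n]\setminus\mu$. For $v,w\in W_{a,b}$, $\#\lambda=a$ and any $\mu\subseteq[n]$, define
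\begin{align*}
G_w^\mu&:=\text{the coefficient of }\sigma(n-\#\mu,\overline w)\,\ket{\mu^c,o(w)}\text{ in }\Left,\\
H_{\lambda,v}^w&:=\text{the coefficient of }v\text{ in }\Right\bigl(\overline w2^a\,\ket{o(w),\lambda}\bigr)\text{, for the word family}.
\end{align*}
If $\#\nu=b\geq a$, let $\widehat\nu\in W_{a,b}$ be obtained from the word $\nu$ by changing its last $a$ ones into $2$'s.

\begin{proposition}\label{prop:cut}
Let $a=\#\lambda$ and $b=\#\nu$. If $a>b$ then $L_{\lambda,\mu}^\nu=0$. Otherwise
\[L_{\lambda,\mu}^\nu=\frac{t_\mu}{t_\nu}\sum_{w\in W_{a,b}}G_w^\mu\,H_{\lambda,\widehat\nu}^w .\]
\end{proposition}
\begin{proof}
Let $p=n-\#\mu$. Fix the occupied edges and the source clans, and process the left half first. The first $p$ pipes leave through the top. So the full cells of the right half give a product $\tau_{p+i_1}\cdots\tau_{p+i_k}$ with all $i_j\ge1$. By Lemma~\ref{lem:target}(II),
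\[\phi_{p,\nu}\,\tau_{p+i_1}\cdots\tau_{p+i_k}=\sum_\eta c_\eta\,\phi_{p,\eta},\]
where $\eta$ runs over rearrangements of $\nu$. We apply this to the output $\sigma'$ of the left half, followed by the last $a$ points of the initial clan. That concatenation equals $\sigma(p,\eta)$ exactly when $\eta=\eta'1^a$ and $\sigma'=\sigma(p,\eta')$. This is impossible if $a>b$. Otherwise, $\eta'$ and the occupied row ends determine a unique $w\in W_{a,b}$ with $\overline w=\eta'$, and $\widehat\eta=\overline w2^a$.

The coefficient functionals of the word family obey the same rule as in Lemma~\ref{lem:target}(II). The words $\eta$ and $\widehat\eta$ have the same descents, and $\widehat{s_i\eta}=s_i\widehat\eta$ at a descent $i$. Hence $c_\eta$ is the coefficient of $\widehat\nu$ in $\tau_{i_1}\cdots\tau_{i_k}\widehat\eta$. Now sum over all choices.
\end{proof}

\subsection{Cutting the structure coefficients}
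Let $X_\nu=\overline{{\sf B}V_\nu}$, let $\partial X_\nu$ be the complement of its open orbit, and put $\xi_\nu=[\OO_{X_\nu}(-\partial X_\nu)]$. We use the following standard facts, which hold for all flag varieties.
\begin{itemize}
\item[(F.1)] The bases $\{\OO^\mu\}$ and $\{\xi_\nu\}$ are dual under the pairing $\chi(\alpha\cdot\beta)$ \cite{GKu,Brion}. Hence $K_{\lambda,\mu}^\nu$ is the coefficient of $\xi_\mu$ in $\OO^\lambda\xi_\nu$.
\item[(F.2)] Under a projection of flag varieties, the structure sheaf class of a Schubert variety pushes forward to that of its image, and pulls back to that of its preimage \cite{BK}. By (F.1), if a ${\sf B}$-orbit maps isomorphically onto its image, then its class $\xi$ pushes forward to the class $\xi$ of the image.
\item[(F.3)] The Weyl group acts on $K_{\sf T}$ by ring automorphisms extending its action on $\Lambda$. Let $s$ be the reflection in a simple root $u$, and $\Omega$ a ${\sf B}$-stable Schubert variety. If $s\Omega=\Omega$ then $s[\OO_\Omega]=[\OO_\Omega]$. Otherwise $s[\OO_\Omega]=u[\OO_\Omega]+(1-u)[\OO_{\Omega'}]$, where $\Omega'$ is swept out from $\Omega$ by the minimal parabolic subgroup of $s$. For ${\sf B}_-$-stable varieties, replace $u$ by $u^{-1}$. This restates the action of the left Demazure operators \cite{MNS}.
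\end{itemize}

Let $\Fl_{a,b}$ be the variety of flags $A\subseteq B\subseteq E$ of dimensions $a$ and $b$. Write $E_\kappa=\langle e_i:i\in\kappa\rangle$. For $w\in W_{a,b}$, let $Y_w\subseteq\Fl_{a,b}$ be the closure of the orbit of $(E_{\{i:w_i=2\}},E_{\{i:w_i\ge1\}})$ under ${\sf B}\cap{\sf GL}(E)$, and put $\OO_w=[\OO_{Y_w}]$. For the decreasing word, $Y_w$ is a point. The case $a=0$ gives $Y_\nu\subseteq\Gr_b(E)$, whose preimage in $\Fl_{a,b}$ is $Y_{\widehat\nu}$. Let $\overline\OO{}^\lambda$ be the class of the opposite Schubert variety of $E_\lambda$ in $\Gr_a(E)$, or any pullback of it. The Pl\"ucker coordinate indexed by $\nu$ cuts out the reduced boundary of $Y_\nu$, so
\begin{equation}\label{eq:plucker}
\OO_\nu\cdot\det B=t_\nu\,[\OO_{Y_\nu}(-\partial Y_\nu)].
\end{equation}

Let $B^\perp\subseteq E^*$ be the annihilator of $B$, and define
\[Z_{a,b}=\{(A,B,V)\in\Fl_{a,b}\times X: A\oplus B^\perp\subseteq V\}.\]
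In type $D$ we require $V$ to lie in the component of $B\oplus B^\perp$. Let $\pi$ and $\psi$ be the projections to $\Fl_{a,b}$ and $X$. The map $\pi$ is a locally trivial bundle whose fiber is a maximal isotropic Grassmannian of rank $b-a$. This fiber has dimension $d(b-a)$, where $d(m)=\binom{m+1}2$ in type $C$ and $d(m)=\binom m2$ in type $D$. Let $D\subset Z_{a,b}$ be the reduced divisor where the projection $V/B^\perp\to B$ is not invertible. It meets each fiber in the complement of the big cell. Define
\[\Phi:K_{\sf T}(\Fl_{a,b})\to K_{\sf T}(X),\qquad\Phi(\alpha)=\psi_*\bigl(\pi^*(\alpha\cdot\det B)\cdot\OO(-D)\bigr).\]
Everything here is ${\sf GL}(E)$-equivariant, so $\Phi$ commutes with $S_n$. Put $\zeta_\mu:=t_\mu\xi_\mu$, and define $g_w^\mu,h_{\lambda,v}^w\in\Lambda$ by
\[\Phi(\OO_w)=\sum_\mu g_w^\mu\,\zeta_\mu,\qquad\qquad\overline\OO{}^\lambda\cdot\OO_v=\sum_wh_{\lambda,v}^w\,\OO_w .\]

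\begin{lemma}\label{lem:zeta}
For $a=0$ and any $\nu\subseteq[n]$, we have $\Phi(\OO_\nu)=\zeta_\nu$.
\end{lemma}
\begin{proof}
The map $(B,V)\mapsto(B^\perp\subseteq V)$ identifies $\pi^{-1}(Y_\nu)$ with a ${\sf B}$-stable Schubert variety in an isotropic flag variety. Its open orbit is the complement of $\pi^{-1}(\partial Y_\nu)\cup D$, and $\psi$ maps this orbit isomorphically onto ${\sf B}V_\nu$. Since $(Z_{0,b},D)$ is locally trivial over $\Gr_b(E)$, the ideal of this boundary is the product of the ideals of its two parts. Now apply (\ref{eq:plucker}) and (F.2).
\end{proof}

\begin{proposition}\label{prop:geomcut}
Let $a=\#\lambda$ and $b=\#\nu$, both even in type $D$. If $a>b$ then $K_{\lambda,\mu}^\nu=0$. Otherwise
\[K_{\lambda,\mu}^\nu=\frac{t_\mu}{t_\nu}\sum_{w\in W_{a,b}}g_w^\mu\,h_{\lambda,\widehat\nu}^w .\]
\end{proposition}
\begin{proof}
On $X^\lambda$ we have $\dim(V\cap E)\ge a$. On $X_\nu$ the projection of $V$ to $E$ has dimension at most $b$. So if $a>b$ these varieties are disjoint and $\OO^\lambda\xi_\nu=0$. Assume $a\le b$. By (F.1), it suffices to show
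\begin{equation}\label{eq:richardson}
\OO^\lambda\zeta_\nu=\Phi(\overline\OO{}^\lambda\cdot\OO_{\widehat\nu}).
\end{equation}

Let $Z'$ be the smooth variety of pairs $(A,V)$ with $A\in\Gr_a(E)$, $A\subseteq V$, and $V$ in the component of $V_\lambda$. Let $\psi':Z'\to X$ be the projection. The preimage in $Z'$ of the opposite Schubert variety of $E_\lambda$ is a ${\sf B}_-$-stable Schubert variety in an isotropic flag variety, with image $X^\lambda$. By (F.2), $\OO^\lambda=\psi'_*\overline\OO{}^\lambda$.

If an isotropic $V$ contains $A$ and $B^\perp$, then $A\subseteq B$. This holds in families, so $Z'\times_XZ_{0,b}=Z_{a,b}$ as schemes. Since $d(m)=d(a)+d(m-a)+a(m-a)$, we have
\[\dim Z'-\dim X=-d(a)=\dim Z_{a,b}-\dim Z_{0,b}.\]
Thus this fiber product of smooth varieties has the expected dimension, and so is Tor-independent. Let $f:Z_{a,b}\to Z_{0,b}$ forget $A$. Base change gives $\psi^*\OO^\lambda=f_*\overline\OO{}^\lambda$ on $Z_{0,b}$.

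The determinant of $V/B^\perp\to B$ vanishes along $D$ to order one in type $C$. In type $D$ it vanishes to order two, being locally the square of a Pfaffian. So at a fixed point $(E_\alpha,E_\beta,V_\kappa)$, the line bundle $\OO(-D)$ has character $(t_\kappa/t_\beta)^2$ in type $C$ and $t_\kappa/t_\beta$ in type $D$. These do not involve $\alpha$, so $f^*[\OO(-D)]=[\OO(-D)]$ by localization. Now (\ref{eq:richardson}) follows from Lemma~\ref{lem:zeta} and the projection formula.
\end{proof}

By Propositions~\ref{prop:cut} and~\ref{prop:geomcut}, Theorem~\ref{thm:main}(I) follows from:

\begin{theorem}\label{thm:halves}
Let $0\le a\le b\le n$, with $b-a$ even in type $D$. Then $g_w^\mu=G_w^\mu$ and $h_{\lambda,v}^w=H_{\lambda,v}^w$ for all $v,w\in W_{a,b}$, all $\lambda$ with $\#\lambda=a$, and all $\mu\subseteq[n]$.
\end{theorem}

\section{Structure of the proof of Theorem~\ref{thm:halves}}\label{sec:structure}

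Fix $1\le i<n$ and put $u=t_{i+1}/t_i$. On $\Lambda$, the reflection $s_i$ exchanges $t_i$ and $t_{i+1}$. Define a matrix $R$, indexed by words, as follows. If $w_i\le w_{i+1}$, then $R(w,w)=1$. If $w_i>w_{i+1}$, then $R(w,w)=u$ and $R(w,s_iw)=1-u$. All other entries are zero.

\begin{proposition}[Key recurrences]\label{prop:rec}
\begin{align}
\sum_{w'}R(w,w')\,g_{w'}^\mu&=\sum_{\mu'}s_i(g_w^{\mu'})\,R(\mu',\mu),\label{eq:rec1}\\
\sum_{v'}R(v,v')\,h_{\lambda,v'}^w&=\sum_{\kappa,w'}R(\lambda^c,\kappa^c)\,s_i(h_{\kappa,v}^{w'})\,R(w',w).\label{eq:rec2}
\end{align}
\end{proposition}
\begin{proof}
By (F.3), $s_i\OO_w=\sum_{w'}R(w,w')\OO_{w'}$. By Lemma~\ref{lem:zeta}, also $s_i\zeta_{\mu'}=\sum_\mu R(\mu',\mu)\zeta_\mu$. Comparing coefficients in $\Phi(s_i\OO_w)=s_i\Phi(\OO_w)$ gives (\ref{eq:rec1}).

Apply $s_i$ to the formula of (F.3) for $s_i\overline\OO{}^\lambda$. This gives $\overline\OO{}^\lambda=\sum_\kappa R(\lambda^c,\kappa^c)\,s_i\overline\OO{}^\kappa$. Hence
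\[\overline\OO{}^\lambda\cdot s_i\OO_v=\sum_\kappa R(\lambda^c,\kappa^c)\,s_i(\overline\OO{}^\kappa\cdot\OO_v).\]
Comparing coefficients of $\OO_w$ gives (\ref{eq:rec2}).
\end{proof}

If $w_i>w_{i+1}$, then (\ref{eq:rec1}) expresses $(1-u)g_{s_iw}^\mu$ in terms of the $g_w^{\mu'}$. Likewise, if $v_i>v_{i+1}$, then (\ref{eq:rec2}) expresses $(1-u)h_{\lambda,s_iv}^w$ in terms of the $h_{\kappa,v}^{w'}$. Every word of $W_{a,b}$ is obtained from the decreasing word by successively undoing descents. So a solution of either recurrence is determined by its values at the decreasing word.

Propositions~\ref{prop:baseH} and~\ref{prop:baseG} show that $h=H$ and $g=G$ at the decreasing word. Proposition~\ref{prop:latticerec} shows that $G$ and $H$ satisfy the recurrences. Together these prove Theorem~\ref{thm:halves}.\qed

\section{The base cases of the recurrences}\label{sec:base}

\begin{proposition}\label{prop:baseH}
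If $v=2^a1^{b-a}0^{n-b}$, then $h_{\lambda,v}^w=H_{\lambda,v}^w$.
\end{proposition}
\begin{proof}
Here $Y_v$ is the point $(E_{[a]},E_{[b]})$. So $h_{\lambda,v}^w$ is $1$ if $\lambda=[a]$ and $w=v$, and is $0$ otherwise.

In the right half, letters travel north and east. One that enters in column $n+j$ can reach only the sinks of rows $\ge j$. One that enters in row $i$ can reach only the sinks of rows $\le i$. The $2$'s must reach the first $a$ sinks, so $\lambda=[a]$ and they go straight up. The other letters must reach the last $n-a$ sinks, so they enter in the last $n-a$ rows and go straight across. Thus $w=v$. This filling has no blank cell, elbow or bump, so its weight is $1$.
\end{proof}

For the left half we remove the first row. Let $X'$ be the analogue of $X$ for $\langle e_2,\dots,e_n\rangle$, and mark its classes with primes. Define $\iota:X'\to X$ by $\iota(V)=V\oplus\langle e_1\rangle$.

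For $\kappa\subseteq\{2,\dots,n\}$ and $\mu\subseteq[n]$, consider the fillings of the cells $(1,1),\dots,(1,n)$ such that:
\begin{itemize}
\item the occupied top edges are in the columns $j\notin\mu$, the occupied bottom edges are in the columns $j\ge2$ with $j\notin\kappa$, and the right end of the row is unoccupied;
\item no cell is full;
\item the source clan is $\emptyset$ or $\bl$ in type $C$, and $\emptyset$ or $\arc{}$ in type $D$.
\end{itemize}
Weight such a filling by the factors of its source, j-elbows and blank cells. Let $\Theta_\kappa^\mu$ be the total weight.

\begin{lemma}\label{lem:row}
$t_1\,\iota_*\zeta'_\kappa=\sum_\mu\Theta_\kappa^\mu\,\zeta_\mu$.
\end{lemma}
\begin{proof}
For $i\ge2$, the map $\iota_*$ commutes with $s_i$. So the coefficients of the left side satisfy (\ref{eq:rec1}) for $i\geq 2$, with $\kappa$ in place of $w$. The $\Theta_\kappa^\mu$ satisfy the same equations: this is identity (Y.2) of Lemma~\ref{lem:local} below, for the Hecke family $\mathcal M_m=\Lambda$ with every $\tau_j=0$. Hence we may assume $\kappa=\{2,\dots,b\}$ for some $b\ge1$.

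Working leftward from the end of the row, the cells in columns $>b$ must be vertical. If the right edge of the source is occupied, that pipe runs to a j-elbow in a column $k\le b$. All remaining cells are blank. Put $\Pi_k=\prod_{k<j\le b}(1-t_1t_j)$. Then the right side of the lemma is
\begin{equation}\label{eq:row}
\begin{aligned}
&(1-t_1^2)\Pi_1\zeta_{[b]}+t_1\Pi_1\zeta_{[b]\setminus1}+\sum_{k=2}^bt_1^2t_k\Pi_k\,\zeta_{[b]\setminus k}&&\text{(type $C$)},\\
&\Pi_1\zeta_{[b]}+\sum_{k=2}^bt_1t_k\Pi_k\,\zeta_{[b]\setminus\{1,k\}}&&\text{(type $D$)}.
\end{aligned}
\end{equation}

To compute the left side, let $\iota^-(V)=V\oplus\langle e_1^*\rangle$. By Lemma~\ref{lem:zeta} for $X'$, the class $\iota^-_*\zeta'_\kappa$ is the image under $\Phi$ of the class of the point $E_\kappa\in\Gr_{b-1}(E)$. In the projective space of hyperplanes $B\subset E_{[b]}$, the locus $\{B\ni e_j\}$ has class $\gamma_j=1-t_j[E_{[b]}/B]^{-1}$. The point $E_\kappa$ has class $\gamma_2\cdots\gamma_b$, and $Y_{[b]\setminus k}$ has class $\gamma_1\cdots\gamma_{k-1}$. Using $\gamma_k=(1-t_k/t_1)+(t_k/t_1)\gamma_1$ for $k=b,b-1,\dots,2$ in turn,
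\[\gamma_2\cdots\gamma_b=\sum_{k=1}^b\frac{t_k}{t_1}\prod_{k<j\le b}\Bigl(1-\frac{t_j}{t_1}\Bigr)\,\gamma_1\cdots\gamma_{k-1}.\]
By Lemma~\ref{lem:zeta}, $\iota^-_*\zeta'_\kappa=t_\kappa\sum_{k=1}^b\prod_{k<j\le b}(1-t_j/t_1)\,\xi_{[b]\setminus k}$.

Let $\theta$ be an isometry that exchanges the lines $\langle e_1\rangle$ and $\langle e_1^*\rangle$ and fixes the other basis vectors. It inverts $t_1$, and $\iota=\theta\iota^-$. Therefore
\[t_1\,\iota_*\zeta'_\kappa=t_{[b]}\sum_{k=1}^b\Pi_k\,\theta\xi_{[b]\setminus k}.\]
In type $C$, $\theta$ is the reflection in the simple root $t_1^2$. By (F.3) for the classes $\OO^\mu$, and (F.1), we get $\theta\xi_\mu=t_1^2\xi_\mu$ if $1\in\mu$, and $\theta\xi_\mu=\xi_\mu+(1-t_1^2)\xi_{\mu\cup1}$ otherwise. In type $D$, $\theta$ normalizes ${\sf B}$, so $\theta\xi_\mu=\xi_{\mu\triangle\{1\}}$. In both cases we obtain (\ref{eq:row}).
\end{proof}

\begin{proposition}\label{prop:baseG}
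If $w=2^a1^{b-a}0^{n-b}$, with $b-a$ even in type $D$, then $g_w^\mu=G_w^\mu$.
\end{proposition}
\begin{proof}
We induct on $n$. The case $n=0$ is trivial.

\smallskip
\noindent{\sf Case 1: ($a>0$):} Write $w=2w'$. Both $Y_w$ and $Y_{w'}$ are points, and $\iota$ identifies the fibers of $\pi$ over them. So $\Phi(\OO_w)=t_1\iota_*\Phi'(\OO_{w'})$, and Lemma~\ref{lem:row} gives $g_w^\mu=\sum_\kappa\Theta_\kappa^\mu g_{w'}^\kappa$. By induction, it suffices to prove the same identity for $G$.

Process row $1$ last. Since $w_1=2$, every pipe in this row leaves through the top. By Lemma~\ref{lem:target}(I), a filling with a full cell in row $1$ contributes nothing. For the other fillings, the final clan is the clan of the source $(1,1)$ followed by the output of rows $2,\dots,n$. This is a target clan exactly when the source clan is one of those allowed in $\Theta$ and the output of rows $2,\dots,n$ is the corresponding target clan. Hence $G_w^\mu=\sum_\kappa\Theta_\kappa^\mu G_{w'}^\kappa$.

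\smallskip
\noindent{\sf Case 2: ($a=0$):} By Lemma~\ref{lem:zeta}, $g_w^\mu$ is $1$ if $\mu=[b]$, and $0$ otherwise. In a filling counted by $G_w^\mu$, all row ends are occupied. The last point of the clan leaves the source $(n,n)$ to the right and takes part in no meeting.

\noindent{\sf Subcase 2.1: ($w_n=0$):} The last point is on an arc, so the source $(n,n)$ has clan $\arc{}$. Its partner starts up column $n$, and every meeting of this partner is a crossing. The partner must leave through the top, so column $n$ consists of crossings and $n\notin\mu$. Deleting this column and this arc is a weight-preserving bijection onto the fillings for $1^b0^{n-1-b}$.

\noindent{\sf Subcase 2.2: ($w=1^n$, type $C$):} The last point is white. So the source $(n,n)$ has clan $\wh$, and only its right edge is occupied. As all row ends are occupied, the inner cells of column $n$ are horizontal, and $n\in\mu$. Deleting the column reduces to $1^{n-1}$.

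\noindent{\sf Subcase 2.3: ($w=1^n$, type $D$):} The source $(n,n)$ has clan $\arc{}$. The last two points of the target are joined, so $(n-1,n)$ is not a crossing. It is therefore an r-elbow, and the source $(n-1,n-1)$ is empty. The remaining cells of the last two columns are horizontal, and $n-1,n\in\mu$. Deleting these columns reduces to $1^{n-2}$.

In each subcase the deleted cells have weight $1$, and we are done by induction.
\end{proof}

\section{The recurrences for clan pipe dreams}\label{sec:local}

The following lemma is proved by direct computation in Appendix~\ref{sec:appendix}. The first two identities are Yang-Baxter equations, and the last is a reflection equation.

\begin{lemma}[Local identities]\label{lem:local}
For any Hecke family,
\begin{itemize}
\item[(Y.1)] $\sR_2\,\sL_1(z)\,\sL_2(uz)=\sL_1(uz)\,\sL_2(z)\,\sR_1$;
\item[(Y.2)] $\sL_2(uz)\,\sL_1(z)\,\sR^*_2=\sR^*_1\,\sL_2(z)\,\sL_1(uz)$;
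\item[(Y.3)] $\rho\,(\sU\otimes\sU)\,\sL_2(u)=(\sU\otimes\sU)\,\sL_2(u^{-1})\,\sR_1\sR^*_3$.
\end{itemize}
For the clan family, with $u=y/x$,
\begin{itemize}
\item[(Y.4)] $\sR_3\,\sL_2(xy)\,\sK(x)\sK(y)=\sR_1^*\,\sL_2(xy)\,\sK(y)\sK(x)$.
\end{itemize}
\end{lemma}

Meetings are compatible with concatenation. So (Y.4) remains true when further sources are concatenated on either side.

\begin{proposition}\label{prop:latticerec}
$G$ satisfies \textup{(\ref{eq:rec1})}, and $H$ satisfies \textup{(\ref{eq:rec2})}.
\end{proposition}
\begin{proof}
Let $u=t_{i+1}/t_i$. Attach $\sR$ to the right ends of rows $i,i+1$ of the left half. By (Y.1), we may move it leftward through the columns $n,\dots,i+2$. By (Y.4), at the sources $(i,i)$ and $(i+1,i+1)$ it turns into $\sR^*$ on columns $i,i+1$. By (Y.2), we may move this upward through the rows $i-1,\dots,1$. In each cell that is passed, $t_i$ and $t_{i+1}$ are exchanged, and no other cell involves them. Thus
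\begin{equation}\label{eq:left}
\sR_{n+i}\,\Left=\sR_i^*\,s_i(\Left),
\end{equation}
where $s_i$ acts on coefficients only. Let $\langle\mu,w|$ be the functional that defines $G_w^\mu$. The definitions of $\sR$ and $\sR^*$ give
\[\langle\mu,w|\,\sR_{n+i}=\sum_{w'}R(w,w')\langle\mu,w'|,\qquad\quad\langle\mu,w|\,\sR_i^*=\sum_{\mu'}R(\mu',\mu)\langle\mu',w|.\]
When both positions are occupied, these use parts (II) and (I) of Lemma~\ref{lem:target}, respectively. Applying $\langle\mu,w|$ to (\ref{eq:left}) gives (\ref{eq:rec1}).

In the right half, attach $\rho$ to the sinks of rows $i,i+1$. The cell $(i+1,n+i)$ has root $u$. So (Y.3) turns $\rho$ into $\sR$ on rows $i,i+1$ and $\sR^*$ on columns $n+i,n+i+1$. Move the first leftward by (Y.1). Move the second downward by (Y.2), read from right to left. We get
\[\bigl(1+(1-u)\tau_i\bigr)\,\Right=s_i(\Right)\,\sR_i\,\sR^*_{n+i}.\]
In the word family, $1+(1-u)\tau_i$ has matrix $R$. Write $\ket{w;\lambda}=\overline w2^a\ket{o(w),\lambda}$. Then $\sR_i\ket{w;\lambda}=\sum_{w'}R(w',w)\ket{w';\lambda}$ and $\sR^*_{n+i}\ket{w;\lambda}=\sum_\kappa R(\lambda^c,\kappa^c)\ket{w;\kappa}$. Taking the coefficient of $v$ in the image of $\ket{w;\lambda}$ gives (\ref{eq:rec2}).
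\end{proof}

This completes the proof of Theorem~\ref{thm:halves}, and so of Theorem~\ref{thm:main}(I).

\section{Positivity}\label{sec:positivity}

Fix $P\in\CPD(\lambda,\mu,\nu)$, and put $a=\#\lambda$ and $p=n-\#\mu$. Let $e$ be the number of blank cells. In type $C$, let $e'$, $c$ and $c'$ count the sources with clan $\emptyset$, $\arc{}$ and $\wh\bl$. In type $D$, put $e'=c=c'=0$.

\begin{lemma}\label{lem:sign}
$(\mathtt{bump}(P)+c')-(e+e')=|\nu|-|\lambda|-|\mu|$.
\end{lemma}
\begin{proof}
Let $f$ be the number of full cells. The initial clan has $\ell=c$. Counting inversions shows $\ell(\sigma(p,\nu))=|\nu^c|$. Hence $f-\mathtt{bump}(P)=|\nu^c|-c$.

Along a pipe, the quantity $j-i$ increases by one from each cell $(i,j)$ to the next. So the total number of visits of pipes to inner cells is
\[n(n-1)+\sum_{j\notin\mu}(j-1)-\sum_{j\in\lambda}(j-1).\]
There are $n(n-1)$ inner cells, so this total also equals $n(n-1)+f-e$. In type $D$ we get $f-e=|\mu^c|-|\lambda|$. In type $C$ we get $f-e=|\mu^c|-|\lambda|-(p-a)$, and $p-a=c+c'-e'$ because the sources emit $n+p-a$ pipes. Subtracting the equation of the first paragraph gives the lemma.
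\end{proof}

The proof of Proposition~\ref{prop:cut} attaches a word $w$ to $P$. The left half has output $\sigma(p,\overline w)$, and the right half carries the word $\overline w2^a$ to $\pm\widehat\nu$. Let $\kappa=\{i:w_i\ne0\}$. Let $\pm t_k^{\omega_k}$ be the factor of the source $(k,k)$ if it is nonempty, and put $\omega_k=0$ if it is empty. Define
\[m_{\rm left}=\frac{t_\mu}{t_\kappa}\prod_kt_k^{\omega_k}\prod_{\substack{{\sf x}\text{ j-elbow}\\ \text{in left half}}}z({\sf x}),\qquad\qquad m_{\rm right}=\frac{t_\kappa}{t_\nu}\prod_{\substack{{\sf x}\text{ j-elbow}\\ \text{in right half}}}z({\sf x}).\]
By Lemma~\ref{lem:sign},
\begin{equation}\label{eq:signed}
(-1)^{|\nu|-|\lambda|-|\mu|}\wt(P)=m_{\rm left}\,m_{\rm right}\prod_z(z-1).
\end{equation}
Here $z$ runs over the roots of the blank cells and, in type $C$, the roots $t_k^2$ of the empty sources. These are distinct. So Theorem~\ref{thm:main}(II) follows from Lemmas~\ref{lem:right} and~\ref{lem:left} below.

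\begin{lemma}\label{lem:right}
$m_{\rm right}$ is the product of the roots of a set of nonblank cells of the right half.
\end{lemma}
\begin{proof}
Follow a letter $0$ that enters the right half in row $i$ and reaches the sink of row $i'$. By telescoping, the product of $z({\sf x})$ over the cells where it turns north is $t_i/t_{i'}$ times the product over the cells where it turns east. The product of $t_i/t_{i'}$ over all $0$'s is $t_\nu/t_\kappa$. A $0$ never turns north in a full cell, since there the letter that turns north is the larger one. Hence $m_{\rm right}$ is the product of $z({\sf x})$ over the j-elbows that carry a $1$ or a $2$, and the cells where a $0$ turns east.
\end{proof}

{\bf Line $k$} is the path in the left half that runs down column $k$ from the top of the board to the source $(k,k)$, and then along row $k$ to its right end.

\begin{lemma}\label{lem:line}
Suppose every edge crossed by line $k$ is occupied and the source $(k,k)$ has clan $\arc{}$. Then all meetings on line $k$ are crossings, and the points at its two ends are joined.
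\end{lemma}
\begin{proof}
Process the rows below row $k$, and then row $k$. The right end of the arc meets only points from later sources. These are fixed or joined among themselves, so they and their partners lie to the right of the left end of the arc. Hence each meeting is a crossing, and the right end travels straight along row $k$. Next process the columns to the left of column $k$, and then column $k$. Symmetrically, the left end travels straight up. The remaining cells involve neither end.
\end{proof}

\begin{lemma}\label{lem:left}
$m_{\rm left}$ has no negative exponent and is a product of positive roots.
\end{lemma}
\begin{proof}
Let $J_k$ be the number of j-elbows on line $k$. The exponent of $t_k$ in $m_{\rm left}$ is
\[\delta_k=J_k+\omega_k+\mathbf 1_{w_k=0}-\mathbf 1_{k\notin\mu}.\]
Suppose $k\notin\mu$ and $J_k=\omega_k=0$. Then column $k$ is occupied from the top down to the source. Since $\omega_k=0$, the source has clan $\arc{}$, and then row $k$ is occupied to its end. By Lemma~\ref{lem:line}, $w_k=0$. Thus $\delta_k\ge0$ in all cases.

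Next, $\sum_k\delta_k\equiv\sum_k\omega_k-(\#\kappa-\#\mu)\pmod2$, and $\#\kappa-\#\mu$ is the size of the first group of $\sigma(p,\overline w)$. In type $D$ this size is even and every $\omega_k=0$. In type $C$ it is the number of black points. The sources emit a number of black points congruent to $\sum_k\omega_k$, and merges remove them in pairs. So $\sum_k\delta_k$ is even in both types. This settles type $C$, where every $t_it_j$ is a positive root.

In type $D$ we have $t_j^2=(t_1t_j)(t_j/t_1)$ for $j\ge2$. So it remains to prove $\delta_1\le\sum_{k\ge2}\delta_k$. Let $N_k$ be the number of r-elbows on line $k$. Along the line, occupancy is switched on at r-elbows, is switched off at j-elbows, and is otherwise unchanged. Hence $N_k-J_k=\mathbf 1_{w_k\neq2}-\mathbf 1_{k\notin\mu}$, that is,
\[\delta_k=N_k-\mathbf 1_{w_k=1}.\]
Suppose $(1,k)$ is an r-elbow and $\delta_k=0$. Then $w_k=1$ and line $k$ has no other r-elbow. So all its edges except the top one are occupied. By Lemma~\ref{lem:line} for rows $2,\dots,n$, the point entering $(1,k)$ is joined to the point at the end of row $k$. Since $w_k=1$, it cannot leave through the top. So it runs to the end of row $1$. It follows that $w_1=1$ and that $(1,k)$ is the last r-elbow of row $1$. Thus at most $\mathbf 1_{w_1=1}$ of the r-elbows $(1,k)$ have $\delta_k=0$, and $\sum_{k\ge2}\delta_k\ge N_1-\mathbf 1_{w_1=1}=\delta_1$.
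\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:typeA}]
Here $a=b$, so $\Fl_{a,b}=\Gr_a(E)$ and $w$ has no $1$'s. By (F.1), (\ref{eq:plucker}) and Theorem~\ref{thm:halves},
\[\overline K{}_{\lambda,\mu}^\nu=\frac{t_\mu}{t_\nu}h_{\lambda,\widehat\nu}^{\widehat\mu}=\frac{t_\mu}{t_\nu}H_{\lambda,\widehat\nu}^{\widehat\mu}.\]
The substitution $t_i\mapsto qt_i$ fixes $t_\mu/t_\nu$ and the roots of the right half. At $q=0$, each factor $1-z$ of the left half becomes $1$. So $P$ survives exactly when every $J_k=\omega_k=0$.

In that case, as in the proof of Lemma~\ref{lem:left}, each line $k\notin\mu$ is entirely occupied, has source clan $\arc{}$, and has $w_k=0$. Counting zeros gives $w=\widehat\mu$. For $k\in\mu$ the right end of row $k$ is therefore unoccupied, and $J_k=\omega_k=0$ forces all of line $k$ to be unoccupied. Conversely, by Lemma~\ref{lem:line}, this left half has the required output and no bump. Hence the specialization of $L_{\lambda,\mu}^\nu$ is $(t_\mu/t_\nu)H_{\lambda,\widehat\nu}^{\widehat\mu}$.

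The left half has $\binom{a+1}{2}$ blank cells and empty sources. This is also the difference between the codimensions indexed by an $a$-element set in $X$ and in $\Gr_a(E)$. So, with $|\cdot|$ now denoting codimension in $\Gr_a(E)$, equation (\ref{eq:signed}) shows that the specialized weight is $(-1)^{|\nu|-|\lambda|-|\mu|}m_{\rm right}\prod(z({\sf x})-1)$, over the blank cells ${\sf x}$ of the right half. This is the sign meant in the corollary. Expand each root in Lemma~\ref{lem:right} as $1+(z-1)$ to obtain a sum of square-free monomials.
\end{proof}

\appendix
\section{Proof of Lemma~\ref{lem:local}}\label{sec:appendix}

We use $\rho\tau=\tau\rho=u\tau$ throughout.

\smallskip
\noindent{\bf (Y.1):} Put $z'=uz$. The two sides take the following common values. The last line uses the braid relation.
\[\begin{array}{c|l}
\text{input}&\text{output}\\ \hline
000&(1-z)(1-z')\ket{000}\\
100&(1-z')\bigl(z\ket{100}+\ket{010}+(1-u)\ket{001}\bigr)\\
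010&z'\ket{100}+z'\ket{010}+u(1-z')\ket{001}\\
001&\ket{100}+\ket{010}+(1-z')\ket{001}\\
110&z'\tau\ket{110}+z'\rho\ket{101}+\rho\ket{011}\\
101&\tau\ket{110}+\bigl(z'+(1-u)\tau\bigr)\ket{101}+\rho\ket{011}\\
011&u\tau\ket{101}+u\tau\ket{011}\\
111&\bigl(\tau_1\tau_2+(1-u)\tau_1\tau_2\tau_1\bigr)\ket{111}
\end{array}\]

\smallskip
\noindent{\bf (Y.2):} Identity (Y.1) is an equality of matrices over the algebra defined by the Hecke relations. That algebra has an anti-automorphism fixing each $\tau_i$. Apply it and transpose. The matrix $\sL(z)$ is symmetric, and $\sR^*$ is the transpose of $\sR$, so we obtain (Y.2).

\smallskip
\noindent{\bf (Y.3):} Both sides vanish unless exactly two positions are occupied. In the remaining cases the values are:
\[\begin{array}{c|cccccc}
\text{input}&1100&1010&1001&0110&0101&0011\\ \hline
(\sU\otimes\sU)\sL_2(z)&1&1&1-z&\tau&z&1\\
\text{either side of (Y.3)}&\rho&\rho&(1-u)\rho&u\tau&u\rho&\rho
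\end{array}\]

\smallskip
\noindent{\bf (Y.4):} Put $z=xy$ and $S=\sL_2(z)\sK(x)\sK(y)=\sum_oS_o\ket o$. Let $S'$ be $S$ with $x$ and $y$ exchanged. We must show $\sR_3S=\sR_1^*S'$. Write ${\sf C}$ for the clan $(1\,3)(2\,4)$ and ${\sf N}$ for $(1\,4)(2\,3)$. Then $\tau_1{\sf C}=\tau_3{\sf C}={\sf N}$.

\smallskip
\noindent{\sf Type $D$:} Here
\[S=S'=(1-z)\ket{0000}+\arc{}\bigl(z\ket{1100}+\ket{1010}+\ket{0101}+\ket{0011}\bigr)+{\sf C}\ket{1111}.\]
Since $\tau_1\arc{}=0$, both sides equal $S+(1-u)\bigl(\arc{}\ket{1001}-\arc{}\ket{0101}+{\sf N}\ket{1111}\bigr)$.

\smallskip
\noindent{\sf Type $C$:} Put
\[\alpha=\arc{}\wh+y\arc{}\bl-x\wh\bl\wh-z\wh\bl\bl,\qquad\beta=x^2\wh\arc{}+x\bl\arc{}-xz\wh\wh\bl-z\bl\wh\bl.\]
Expanding the definition of $S$ gives:
\[\begin{array}{c|l}
o&S_o\\ \hline
0000&(1-z)(1-x^2)(1-y^2)\\
1000&(1-z)(1-y^2)\,x\,(x\wh+\bl)\\
0100&(1-z)\,y\,\bigl((x+y)\wh+(1+z)\bl\bigr)\\
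0010&(1-z)\bigl((1+z)\wh+(x+y)\bl\bigr)\\
0001&(1-z)(1-x^2)(\wh+y\bl)\\
1100&z\bigl((1-y^2)\arc{}+z\wh\wh+yz\wh\bl+y\bl\wh+\bl\bl\bigr)\\
1010&(1-y^2)\arc{}+z^2\wh\wh+(xz+yz-x)\wh\bl+yz\bl\wh+z\bl\bl\\
1001&(1-z)\,x\,(x\wh\wh+z\wh\bl+\bl\wh+y\bl\bl)\\
0110&y\bigl((x+y)\arc{}-\wh\bl-z\bl\wh\bigr)\\
0101&(1-x^2)\arc{}+z\wh\wh+(xz+yz-y)\wh\bl+xz\bl\wh+z^2\bl\bl\\
0011&(1-x^2)\arc{}+\wh\wh+xz\wh\bl+x\bl\wh+z\bl\bl\\
1110&y\bigl(y\arc{\wh}+\arc{\bl}+z\wh\bl\wh-x\wh\arc{}\bigr)\\
1101&z\alpha+\beta\\
1011&\alpha+\beta\\
0111&\arc{\wh}+x\arc{\bl}-y\arc{}\bl+z\bl\wh\bl\\
1111&{\sf C}-y\arc{\wh}\bl-x\wh\arc{\bl}-z\wh\bl\wh\bl
\end{array}\]
Let $\rho_j=1+(1-u)\tau_j$. The twelve components of (Y.4) in which $o$ begins or ends with $0$ are:
\begin{align*}
S_{0000}&=S'_{0000},&S_{1000}&=S'_{1000}+(1-u)S'_{0100},\\
S_{0010}&=S'_{0010},&S_{1010}&=S'_{1010}+(1-u)S'_{0110},\\
S_{0100}&=uS'_{0100},&S'_{0001}&=uS_{0001}+(1-u)S_{0010},\\
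S_{0110}&=uS'_{0110},&uS'_{0101}&=uS_{0101}+(1-u)S_{0110},\\
S_{1100}&=\rho_1S'_{1100},&S'_{0011}&=\rho_1S_{0011},\\
S_{1110}&=\rho_1S'_{1110},&uS'_{0111}&=\rho_2S_{0111}.
\end{align*}
Each follows by substituting from the table and using $ux=y$. For those involving $\rho_j$, note that $\rho_j$ multiplies a clan by $u$ if its meeting at $j$ is a bump. The only other meetings that occur are $\tau_1\wh\wh=\tau_1\bl\bl=\arc{}$, $\tau_1\wh\arc{}=\arc{\wh}$ and $\tau_2\arc{}\bl=\arc{\bl}$.

The component $1001$ holds because
\[(1-u)(S_{1010}-S'_{0101})=(1-z)\,y\,(y-x)(\wh\wh-\bl\bl)=S'_{1001}-uS_{1001}.\]
For the last three components, put
\[\alpha^\sharp=\arc{}\wh+y\arc{}\bl-y\wh\bl\wh-z\wh\bl\bl,\qquad\beta^\sharp=y^2\wh\arc{}+y\bl\arc{}-yz\wh\wh\bl-y^2\bl\wh\bl.\]
Then
\begin{align*}
\rho_2S_{1011}&=\alpha^\sharp+\beta^\sharp+(1-u)\bigl(\arc{\wh}+y\arc{\bl}\bigr)=S'_{1011}+(1-u)S'_{0111},\\
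\rho_1S'_{1101}&=y^2\alpha^\sharp+\beta^\sharp+(1-u)\,y\,\bigl(y\arc{\wh}+\arc{\bl}\bigr)=uS_{1101}+(1-u)S_{1110},\\
\rho_3S_{1111}&={\sf C}-y\arc{\wh}\bl-y\wh\arc{\bl}-y^2\wh\bl\wh\bl+(1-u)\bigl({\sf N}-y\arc{\wh\bl}\bigr)=\rho_1S'_{1111}.
\end{align*}
This accounts for all sixteen components.\qed

\end{document}
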